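\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calI}{{\mathcal I}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\av}{\mathrm{ave}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Uniformly bounded eigenbases for odd dimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the size of eigenfunctions of the Laplacian on the round sphere $S^d$,
$d\geq 3$ odd, by analyzing each eigenspace on the space of closed geodesics.
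We show that $L^2(S^d)$ has an orthonormal basis of real spherical harmonics
bounded by a constant depending only on $d$, and we extend this to all odd
dimensional spherical space forms. In particular, a closed manifold with a
uniformly bounded orthonormal basis of eigenfunctions need not be flat, which
answers a question of Toth and Zelditch. Using the first band invariant, we also
show that an arbitrarily small potential can destroy this property.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Delta$ be the nonnegative Laplacian of the unit sphere
$S^d\subset\bbR^{d+1}$, acting on $L^2(S^d)$ with its invariant probability
measure. Its eigenvalues are
\[
\lambda_k=k(k+d-1),\qquad k=0,1,2,\dots,
\]
and the corresponding space $\calH_k$ of spherical harmonics has dimension
\[
m_k=\binom{k+d}{d}-\binom{k+d-2}{d}\asymp k^{d-1}.
\]

A normalized element of $\calH_k$ can take values as large as $m_k^{1/2}$. We will
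be concerned with how small all the members of a basis can be. Call an orthonormal
basis $\{F_i\}$ of eigenfunctions on a closed Riemannian manifold a \emph{bounded
eigenbasis} if
\[
\sup_i\|F_i\|_{L^\infty}<\infty .
\]
Flat tori have such bases. Toth and Zelditch \cite{TZ} asked whether this property
forces a manifold to be flat, and proved flatness under additional hypotheses that
include quantum complete integrability. The general question is recorded as open in
\cite[Question 3.8]{EK}. For spheres, the best bounds known to us come from random
bases \cite{Va}, \cite{BL}, and grow like $\sqrt{\log k}$.

The main result of this paper is that \emph{for every odd $d\geq3$ the sphere $S^d$
has a real bounded eigenbasis}, and that so does each of its quotients by a free
isometric action of a finite group. Taking products, one finds that the question
has a negative answer in every dimension greater than two. (See section 5.) We
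prove nothing about even dimensional spheres, or about the stronger condition that
\emph{all} normalized eigenfunctions be uniformly bounded.

Our approach shares a feature with the theory of band invariants, which goes back to Weinstein
\cite{Wei}, and in particular with the paper \cite{GUW} of Guillemin, Uribe and Wang
on the harmonic oscillator. There an eigenvalue cluster is studied on the space of
periodic orbits, where a perturbation is replaced by its average along the orbits.
We use a similar averaging to control eigenfunctions pointwise: the contribution of
a set of orbits to the size of an eigenfunction is bounded by the proportion of the
orbits through a point that belong to the set. This allows us to cut the space of
geodesics into small boxes and to discard neighborhoods of their boundaries. Each
box carries a nearly orthonormal system of wave packets, and in odd dimensions the
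packets can be sorted into large families that hardly overlap. The discarded part
of $\calH_k$ is so thin at every point that a random basis for it can be absorbed
into these families. In section 6 we use the first band invariant to show that the
result is unstable under perturbation by a potential.

The closest earlier work concerns the holomorphic polynomials of degree $k$ on
$S^{2n+1}$, a subspace of $\calH_k$ whose dimension is of order $m_k^{1/2}$. Bourgain
found bounded orthonormal bases of this subspace for $S^3$ in \cite{B1} and for $S^5$
in \cite{B2}. In all dimensions, bounded orthonormal systems spanning a fixed
proportion of it were constructed by Shiffman \cite{Sh}, and any proportion less
than one was reached by Marzo and Ortega-Cerd\`a \cite{MO}. The device of mixing
localized functions by an orthogonal matrix with small entries is taken from these
last two papers. Superpositions of Gaussian beams with little overlap were used by
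Han \cite{Han} in a conditional construction of bounded harmonics on $S^2$. The idea
of diluting a few bad functions among many good ones is due to Olevskii \cite{Ol}.

\section{Clusters and closed geodesics}

Throughout, $d=2n+1$ with $n\geq1$, so that $m_k\asymp k^{2n}$. We take $k$ large
and put
\[
\delta=k^{-1/2}.
\]
The letters $c,C$ denote positive constants independent of $k$. Inner products are
linear in the first variable, and $\|f\|$ is the $L^2$ norm. The dot product is
bilinear. All our finite families have polynomially many members in $k$, so errors
that are $O(k^{-\infty})$ can be summed over them.

\subsection{Gaussian beams}

Let $G$ be the space of oriented great circles. We identify the circle
$\xi\cos t+\eta\sin t$, with $\xi,\eta$ orthonormal, with
$\gamma=\xi\wedge\eta\in\Lambda^2\bbR^{d+1}$. Thus $G$ is a compact manifold of
dimension $4n$, with distance $|\gamma-\gamma'|$ and invariant probability measure
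$d\gamma$, and $-\gamma$ is $\gamma$ with the opposite orientation. The
\emph{Gaussian beam} along $\gamma$ is the unit vector
\[
b_\gamma(x)=c_k\,(\zeta\cdot x)^k\in\calH_k,\qquad \zeta=\xi+i\eta,\qquad
c_k^2=\binom{n+k}{n}\asymp k^n .
\]
It is determined by $\gamma$ up to a phase, and $\overline{b_\gamma}$ is a beam along
$-\gamma$. If $\dist(x,\gamma)$ is the distance from the point $x$ to the circle, then
\begin{equation}\label{size}
|b_\gamma(x)|=c_k\cos^k\dist(x,\gamma)\leq Ck^{n/2}e^{-k\dist(x,\gamma)^2/2}.
\end{equation}

Since $\calH_k$ is irreducible under $SO(d+1)$, its $L^2$ inner product is a
multiple of the Fischer product $P(\partial)\overline Q$. Therefore
\begin{equation}\label{overlap}
\ip{b_\gamma}{b_{\gamma'}}=\bigl(\tfrac12\zeta\cdot\overline{\zeta'}\bigr)^k,\qquad
|\ip{b_\gamma}{b_{\gamma'}}|\leq e^{-ck|\gamma-\gamma'|^2},
\end{equation}
where the inequality holds because $\gamma\mapsto[\zeta]$ embeds $G$ in
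$\mathbb{CP}^d$. By Schur's lemma, every $f\in\calH_k$ satisfies
\begin{equation}\label{resolution}
f=m_k\int_G\ip{f}{b_\gamma}\,b_\gamma\,d\gamma,\qquad
\|f\|^2=m_k\int_G|\ip{f}{b_\gamma}|^2\,d\gamma .
\end{equation}

\subsection{Averaging and pointwise bounds}

For a function $h$ on $S^d$ let
\[
h^{\av}(\gamma)=\frac1{2\pi}\int_0^{2\pi}h(\xi\cos t+\eta\sin t)\,dt .
\]
The circles through a point $x$ form a unit sphere
$G_x=\{x\wedge\eta\}$ of dimension $2n$, the \emph{pencil} at $x$. Let $\nu_x$ be its
uniform probability measure. Integrating over the unit tangent bundle in two ways
gives, for Borel sets $E\subset G$,
\begin{equation}\label{duality}
\int_Eh^{\av}\,d\gamma=\int_{S^d}h(x)\,\nu_x(E)\,dx .
\end{equation}

\begin{proposition}\label{pointwise}
Let $E\subset G$ be a Borel set and let $f\in\calH_k$, $\|f\|=1$. Then
\[
m_k^{-1/2}\|f\|_{L^\infty}\leq\Bigl(\sup_x\nu_x(E)\Bigr)^{1/2}
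+\Bigl(m_k\int_{G\setminus E}|\ip{f}{b_\gamma}|^2d\gamma\Bigr)^{1/2}.
\]
\end{proposition}

\begin{proof}
Fix $x$. The average of $x'\mapsto(x\cdot x')^{2k}$ over $\gamma$ is
$4^{-k}\binom{2k}{k}\cos^{2k}\dist(x,\gamma)$. Hence $|b_\gamma(x)|^2=h^{\av}(\gamma)$
for a nonnegative function $h$. The integral $\int_G|b_\gamma(x)|^2d\gamma$ does not
depend on $x$, so it equals $1$, and \eqref{duality} with $E=G$ shows that
$\int h=1$. Applying \eqref{duality} again,
\[
\int_E|b_\gamma(x)|^2\,d\gamma\leq\sup_{x'}\nu_{x'}(E).
\]
Now evaluate the first formula in \eqref{resolution} at $x$, and use the
Cauchy--Schwarz inequality on $E$ and on $G\setminus E$ separately.
\end{proof}

\subsection{Coordinates on the space of geodesics}

Write $\bbR^{d+1}=\bbC\times\bbC^n$ and $x=(x_0,y)$. For
$Z=(z,w)\in\bbC^n\times\bbC^n$ define $\zeta_Z\in\bbC^{d+1}$ by
\[
\zeta_Z\cdot x=x_0+z\cdot\overline y+w\cdot y-(z\cdot w)\,\overline{x_0}.
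\]
One checks that $\zeta_Z\cdot\zeta_Z=0$ and
\begin{equation}\label{kernel}
\tfrac12\zeta_Z\cdot\overline{\zeta_{Z'}}=H(Z,Z'):=
1+Z\cdot\overline{Z'}+(z\cdot w)\overline{(z'\cdot w')}.
\end{equation}
So $H(Z,Z)^{-1/2}\zeta_Z$ has orthonormal real and imaginary parts. It defines a
beam with a definite phase, along the great circle
\[
\gamma_Z(t)=H(Z,Z)^{-1/2}\bigl(e^{it}-e^{-it}z\cdot w,\ e^{-it}z+e^{it}\overline w\bigr).
\]
For small $c_0$ the map $Z\mapsto\gamma_Z$ is a diffeomorphism from $|Z|\leq c_0$ onto
its image in $G$. By a \emph{chart} we mean this map followed by a rotation of $S^d$.

The next lemma says that the circles with a given value of $w$ do not cross, and
that the same holds for $z$.

\begin{lemma}\label{noncrossing}
If $c_0$ is small enough, then for $|Z|,|Z'|\leq c_0$ and all $x\in S^d$,
\[
|Z-Z'|\leq C\Bigl(\dist(x,\gamma_Z)+\dist(x,\gamma_{Z'})+\min\{|z-z'|,|w-w'|\}\Bigr).
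\]
\end{lemma}

\begin{proof}
The Hopf parametrization
$(z,t)\mapsto\gamma_{(z,0)}(t)=(1+|z|^2)^{-1/2}(e^{it},e^{-it}z)$ embeds
$\{|z|\leq1\}\times\bbR/2\pi\bbZ$ in $S^d$. It is therefore bi-Lipschitz, and so are
its $C^1$-small perturbations, with uniform constants. Hence for $|w|,|w'|\leq c_0$,
\[
|z-z'|\leq C|\gamma_{(z,w)}(t)-\gamma_{(z',w)}(t')|
\leq C|\gamma_Z(t)-\gamma_{Z'}(t')|+C|w-w'| .
\]
Choose $t$ and $t'$ to give the points nearest to $x$. The same argument, starting
from $\gamma_{(0,w)}(t)=(1+|w|^2)^{-1/2}(e^{it},e^{it}\overline w)$, bounds $|w-w'|$
in terms of $|z-z'|$.
\end{proof}

In particular, the projections $Z\mapsto z$ and $Z\mapsto w$ are bi-Lipschitz on
the part of a pencil lying in a chart. As $\nu_x$ is a multiple of Hausdorff
measure on $G_x$, a Borel subset $A$ of a chart satisfies
\begin{equation}\label{projection}
\nu_x(A)\leq C\min\{\operatorname{vol}z(A),\ \operatorname{vol}w(A)\},
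\end{equation}
where $\operatorname{vol}$ is Lebesgue measure on $\bbC^n$.

\section{Wave packets}

\subsection{The flat model}

For $X\in\bbC^N$ let $T_X$ be the unitary phase space translation on $L^2(\bbR^N)$,
and let $e_X=T_Xe_0$ be the coherent state obtained from the ground state $e_0$ of
the harmonic oscillator. Recall that $e_X$ is the tensor product of the $e_{X_i}$,
that $T_Ye_X$ equals $e_{X+Y}$ up to a phase, and that
\begin{equation}\label{coherent}
\ip{e_X}{e_{X'}}=e^{X\cdot\overline{X'}-|X|^2/2-|X'|^2/2},\qquad
\phi=\pi^{-N}\int_{\bbC^N}\ip{\phi}{e_X}\,e_X\,dX .
\end{equation}
We need an orthonormal basis that is well localized in phase space. Such bases
exist if each function is allowed two peaks, as in the Wilson bases of \cite{DJJ}.

\begin{lemma}\label{wilson}
There are an orthonormal basis $\{\phi_j\}$ of $L^2(\bbR)$ and points $a_j\in\bbC$,
with boundedly many in each unit disk, such that for every $A>0$ and all $X\in\bbC$
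\[
|\ip{\phi_j}{e_X}|\leq C_A\bigl((1+|X-a_j|)^{-A}+(1+|X-\overline{a_j}|)^{-A}\bigr).
\]
\end{lemma}

This follows from the local cosine construction of \cite{CM}; see the appendix. As
a consequence,
\begin{equation}\label{schur}
\sup_j\int_\bbC|\ip{\phi_j}{e_X}|\,dX\leq C,\qquad
\sup_X\sum_j|\ip{\phi_j}{e_X}|\leq C .
\end{equation}

\subsection{Boxes in the space of geodesics}\label{boxes}

We will use the scales
\[
R=k^{1/(20n)},\qquad r=R\delta,\qquad \rho=R^2\delta .
\]
Since $d+1$ is even, the antisymmetric matrices of size $d+1$ have a basis
$B_1,\dots,B_L$ consisting of invertible matrices. The functions
$u_l(\xi\wedge\eta)=B_l\xi\cdot\eta$ are linear coordinates on $\Lambda^2\bbR^{d+1}$.
On the pencil $G_x$, the function $u_l$ is the scalar product of $\eta$ with
$B_lx$, a vector orthogonal to $x$ with $c\leq|B_lx|\leq C$. Its distribution under
$\nu_x$ thus has a density that is bounded above, and bounded below near zero,
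uniformly in $x$. For $0<s\leq\rho$ this gives
\begin{equation}\label{walls}
\nu_x\{\dist(u_l,\rho\bbZ)\leq s\}\leq Cs/\rho,\qquad \nu_x\{|u_l|\leq s\}\geq cs .
\end{equation}

Call the sets $\{u_l\in\rho\bbZ\}$ \emph{walls}. They cut $G$ into \emph{pieces},
namely the nonempty sets
\[
\{\gamma:\ \rho j_l<u_l(\gamma)<\rho(j_l+1),\ l=1,\dots,L\},\qquad j_l\in\bbZ .
\]
A piece has diameter at most $C\rho$, and a pencil meets at most $C\rho^{-2n}$
pieces. The pieces come in pairs $P\neq-P$, and we select one from each pair. On
each selected piece we fix a chart centered at one of its points, and use the
rescaled coordinates
\[
X=Z/\delta\in\bbC^{2n}.
\]
Then $|X|\leq CR^2$ on the piece.

Let $|X|_\infty$ be the largest absolute value of the real and imaginary parts of
the coordinates of $X$. For every $Y\in2R(\bbZ+i\bbZ)^{2n}$ such that the cube
$|X-Y|_\infty\leq R$ is contained in the piece, we define a \emph{box} $\calB$ and
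its \emph{core} $\calB^\circ$ by
\[
\calB=\{|X-Y|_\infty\leq R-\sqrt R\},\qquad
\calB^\circ=\{|X-Y|_\infty\leq R-3\sqrt R\}.
\]
The circle $X=Y$ is the \emph{center} $\gamma_\calB$. Because of the margins, the
sets $\pm\calB$ are at distance at least $c\sqrt R\,\delta$ from one another and from
the walls. The centers are at least $cr$ apart.

\begin{lemma}\label{thin}
Let $E$ be the complement in $G$ of all the sets $\pm\calB^\circ$. Then
$\nu_x(E)\leq CR^{-1/2}$ for every $x$.
\end{lemma}

\begin{proof}
Let $C_0$ be a large constant. By \eqref{walls}, the set where
$\dist(u_l,\rho\bbZ)\leq C_0r$ for some $l$ has $\nu_x$-measure at most $C/R$. Since
$E$ and $\nu_x$ are invariant under $\gamma\mapsto-\gamma$, it remains to consider
the other points of $E$ that lie in selected pieces. Such a point belongs to a cube
contained in its piece, but not to the core. So one of its real coordinates is
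within $3\sqrt R$ of $R+2R\bbZ$. Each of these conditions involves $z$ alone or $w$
alone, and \eqref{projection} shows that it defines a subset of the piece of
$\nu_x$-measure at most $CR^{-1/2}\rho^{2n}$. Now sum over the pieces that meet $G_x$.
\end{proof}

\subsection{The packets of a box}

Write $b_X$ for the beam along the circle with rescaled coordinate $X$, with the
phase fixed in \S 2.3. For $|X|,|X'|\leq CR^2$, formula \eqref{kernel} gives
\[
k\log H(\delta X,\delta X')=X\cdot\overline{X'}+O(\tau),\qquad \tau:=R^8/k .
\]
Therefore, by \eqref{overlap} and \eqref{coherent},
\begin{equation}\label{compare}
\ip{b_X}{b_{X'}}=\ip{e_X}{e_{X'}}+O(\tau).
\end{equation}

We say that a function is \emph{carried by} $\calB$ if it has the form
$\int b_X\,d\alpha(X)$, where $\alpha$ is a complex measure on $\calB$ with total
variation bounded independently of $k$. By \eqref{overlap} and the separation of the
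boxes, if $f$ is carried by $\calB$ and $f'$ by $\calB'$, then
\begin{equation}\label{separated}
\ip{f}{\overline{f'}}=O(k^{-\infty}),\qquad\text{and}\qquad
\ip{f}{f'}=O(k^{-\infty})\ \text{ if }\calB\neq\calB'.
\end{equation}

Fix a box $\calB$, centered at $Y$. The functions
$\phi_J=T_Y(\phi_{j_1}\otimes\dots\otimes\phi_{j_{2n}})$ form an orthonormal basis of
$L^2(\bbR^{2n})$, and
\begin{equation}\label{product}
|\ip{\phi_J}{e_X}|=\prod_i|\ip{\phi_{j_i}}{e_{X_i-Y_i}}| .
\end{equation}
Let $\calI=\{j:|a_j|_\infty\leq R-2\sqrt R\}$. This set has at most $CR^2$ elements
and does not depend on the box. The \emph{packets} of $\calB$ are the functions
\[
p_J=\pi^{-2n}\int_\calB\ip{\phi_J}{e_X}\,b_X\,dX\in\calH_k,\qquad J\in\calI^{2n}.
\]
They are carried by $\calB$, by \eqref{schur}. We write $J=(J',J'')\in\calI^n\times\calI^n$
and $X=(X',X'')$, in accordance with $Z=(z,w)$.

\begin{proposition}\label{packets}
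The packets of a box have the following properties.
\begin{enumerate}
\item[(a)] Their Gram matrix differs from the identity by $O(\tau)$ in each entry.
\item[(b)] For every $X\in\calB^\circ$ there is a function $v_X$, carried by $\calB$,
such that $\|v_X\|^2\leq C\tau$ and $b_X-v_X$ is a linear combination of the $p_J$.
\item[(c)] For every $J''$ and every $x$, we have $\sum_{J'}|p_{(J',J'')}(x)|\leq Ck^{n/2}$.
\item[(d)] There is a constant $C_1$ such that $p_J(x)=O(k^{-\infty})$ whenever
$\dist(x,\gamma_\calB)\geq C_1r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Note that $|\overline{a_j}|_\infty=|a_j|_\infty$. So if $J\in\calI^{2n}$, all the
peaks of \eqref{product} are at distance at least $\sqrt R$ from the complement of
$\calB$. By Lemma \ref{wilson} and \eqref{coherent},
\begin{equation}\label{cutoff}
\pi^{-2n}\int_\calB\ip{\phi_J}{e_X}\,e_X\,dX=\phi_J+O(k^{-\infty})
\quad\text{in }L^2(\bbR^{2n}).
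\end{equation}
Together with \eqref{compare}, this proves (a).

For (b), put
\[
v_X=b_X-\sum_{J\in\calI^{2n}}\ip{e_X}{\phi_J}\,p_J .
\]
By \eqref{schur}, $v_X=\int b_{\tilde X}\,d\alpha(\tilde X)$ for a measure $\alpha$ on
$\calB$ of bounded total variation. If $J\notin\calI^{2n}$, all the peaks of
\eqref{product} are at distance at least $\sqrt R$ from $\calB^\circ$, and hence
$\sum_{J\notin\calI^{2n}}|\ip{e_X}{\phi_J}|=O(k^{-\infty})$. With \eqref{cutoff} this
shows that $\int e_{\tilde X}\,d\alpha(\tilde X)=O(k^{-\infty})$. Now \eqref{compare}
gives $\|v_X\|^2\leq C\tau$.

For (c), fix $x$ and $X''$. By Lemma \ref{noncrossing}, the set of $X'$ for which
the circle $(X',X'')$ passes within $s\delta$ of $x$ has diameter at most $Cs$. So
\eqref{size} implies that $\int|b_{(X',X'')}(x)|\,dX'\leq Ck^{n/2}$, the integral
being over the corresponding slice of $\calB$. On the other hand, \eqref{schur} and
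\eqref{product} give
\[
\sum_{J'}|\ip{\phi_{(J',J'')}}{e_X}|\leq C\omega(X''),
\]
where $\omega$ depends on $J''$ and $\int\omega\,dX''\leq C$. Integrating first in
$X'$ and then in $X''$ proves (c).

Finally, every circle in $\calB$ lies within $Cr$ of $\gamma_\calB$. So (d) follows
from \eqref{size}, since $kr^2=R^2$.
\end{proof}

\subsection{Sorting the packets}

Let $Q\subset\calH_k$ be the real span of the real and imaginary parts of all the
packets of all the boxes.

\begin{proposition}\label{classes}
The space $Q$ has an orthonormal basis that can be divided into at most $Ck^n$
classes in such a way that each class $\mathcal C$ satisfies
\begin{equation}\label{classbound}
\sum_{q\in\mathcal C}|q(x)|\leq Ck^{n/2}\qquad\text{for all }x\in S^d .
\end{equation}
\end{proposition}

\begin{proof}
Let $\calM$ be the Gram matrix of the functions $\sqrt2\operatorname{Re}p_J$ and
$\sqrt2\operatorname{Im}p_J$, for all boxes and all $J$. By \eqref{separated} and
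Proposition \ref{packets}(a),
\[
\calM=\calM_0+O(k^{-\infty}),\qquad \|\calM_0-I\|\leq CR^{4n}\tau ,
\]
where $\calM_0$ has one diagonal block, of size at most $CR^{4n}$, for each box.
Since $R^{4n}\tau\to0$, the binomial series gives
$\calM^{-1/2}=\calM_0^{-1/2}+O(k^{-\infty})$ and
$\|\calM_0^{-1/2}-I\|\leq CR^{4n}\tau$.

Applying $\calM^{-1/2}$ to our functions, we obtain an orthonormal basis of $Q$. Each
of its elements is labeled by a box, an index $J$, and a choice of real or
imaginary part. At a point $x$ it differs from the function with the same label by
at most
\[
CR^{4n}\tau\sum_{J\in\calI^{2n}}|p_J(x)|+O(k^{-\infty}),
\]
where the sum is over the packets of the same box. By (c) this sum is at most
$CR^{2n}k^{n/2}$. There are at most $CR^{2n}$ values of $J'$, and
$R^{8n}\tau\leq R^{16n}/k\leq1$. So the new functions still satisfy (c) and (d).

Next we color the boxes. Cover $G$ by finitely many charts, independent of $k$, and
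assign to each center $\gamma_\calB$ one of them that contains it. Divide $\bbC^n$
into cubes of side $r$. The \emph{color} of $\calB$ consists of the assigned chart
and the cube containing the $w$ coordinate of $\gamma_\calB$ in that chart. There are
at most $Cr^{-2n}$ colors. If two centers of the same color pass within $C_1r$ of a
point $x$, then they are at most $Cr$ apart, by Lemma \ref{noncrossing}. Distinct
centers are at least $cr$ apart. So only boundedly many centers of a given color pass
within $C_1r$ of $x$.

Now put two basis functions in the same class if they have the same index $J''$ and
their boxes have the same color. The number of classes is at most
$Cr^{-2n}R^{2n}=Ck^n$. By (d), only boundedly many boxes contribute more than
$O(k^{-\infty})$ to the sum \eqref{classbound}, and by (c) each of them contributes at
most $Ck^{n/2}$.
\end{proof}

\section{The residual subspace}

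Let $W$ be the orthogonal complement of $Q$ in the space of real elements of
$\calH_k$. We have no explicit basis for $W$, but averaging gives good control of
its pointwise size.

\begin{proposition}\label{residual}
Every $f\in W$ satisfies
\begin{equation}\label{Wbound}
\|f\|_{L^\infty}^2\leq CR^{-1/2}m_k\|f\|^2 .
\end{equation}
Moreover, $\dim Q\geq cm_k$ and $\dim W\geq ck^n$.
\end{proposition}

\begin{proof}
Let $f\in W$, $\|f\|=1$. Then $f$ is orthogonal to every packet. In each core choose
a point $X$ at which $|\ip{f}{b_X}|$ is largest, and let $v_\calB=v_X$ be given by
Proposition \ref{packets}(b), so that $\ip{f}{b_X}=\ip{f}{v_\calB}$. By
\eqref{separated}, the Gram matrix of the functions $v_\calB$ has norm at most $C\tau$.
Hence
\[
\sum_\calB|\ip{f}{v_\calB}|^2\leq C\tau .
\]
A core has measure at most $Cr^{4n}\leq CR^{4n}/m_k$. Also
$|\ip{f}{b_{-\gamma}}|=|\ip{f}{b_\gamma}|$, because $f$ is real. So for the set $E$ of
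Lemma \ref{thin},
\[
m_k\int_{G\setminus E}|\ip{f}{b_\gamma}|^2d\gamma\leq CR^{4n}\tau\leq CR^{-1/2}.
\]
Proposition \ref{pointwise} and Lemma \ref{thin} now give \eqref{Wbound}.

If $\{f_i\}$ is an orthonormal basis of $W$, then $\sum_if_i(x)^2$ is the maximum of
$f(x)^2$ over the unit vectors of $W$. Integrating, we get
$\dim W\leq CR^{-1/2}m_k$, and so $\dim Q\geq cm_k$.

For the last assertion, let $P_W$ be the orthogonal projector onto $W\otimes\bbC$.
By \eqref{resolution},
\begin{equation}\label{trace}
\dim W=m_k\int_G\|P_Wb_\gamma\|^2\,d\gamma .
\end{equation}
The set $\{|u_1|\leq\delta\}$ has measure at least $c\delta$, by \eqref{walls} and
\eqref{duality}. A circle $\gamma$ in this set can be moved, within a pencil and by a
distance at most $C\delta$, into the wall $u_1=0$. It is therefore at distance at
least $c\sqrt R\,\delta$ from all the sets $\pm\calB$. By \eqref{overlap}, $b_\gamma$ is
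orthogonal to $Q$ up to $O(k^{-\infty})$, so $\|P_Wb_\gamma\|^2\geq\frac12$. Thus
$\dim W\geq c\delta m_k\geq ck^n$.
\end{proof}

\section{Bounded eigenbases}

\subsection{The case of spheres}

\begin{theorem}\label{main}
For every odd $d\geq3$ there is a constant $C_d$ such that each $\calH_k$ has an
orthonormal basis of real functions $F$ with $\|F\|_{L^\infty(S^d)}\leq C_d$.
\end{theorem}

\begin{proof}
Finitely many values of $k$ only affect the constant, so we may assume $k$ large.

We first merge the classes of Proposition \ref{classes} into groups of comparable
size. Squaring \eqref{classbound} and integrating shows that a class has at most
$Ck^n$ elements. There are at most $Ck^n$ classes, and they have at least $ck^{2n}$
elements in all. Hence, for a small constant $c_1$, at least $c_1k^n$ classes have at
least $c_1k^n$ elements each. Distribute the remaining classes evenly among these,
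so that each receives boundedly many. We obtain at least $c_1k^n$ groups. Each has at
least $c_1k^n$ elements and satisfies \eqref{classbound}, with a larger constant.

Let $D=\dim W$, and choose an orthonormal basis $f_1,\dots,f_D$ of $W$ at random,
according to Haar measure. Distribute the indices $1,\dots,D$ evenly among the
groups, in a fixed way. Since $D\geq ck^n$, each group receives at most $CDk^{-n}$
of them.

Consider an enlarged group, with $N\geq c_1k^n$ members. Apply to it the real
orthogonal matrix
\[
U_{ab}=N^{-1/2}\Bigl(\cos\frac{2\pi ab}N+\sin\frac{2\pi ab}N\Bigr),\qquad
1\leq a,b\leq N,
\]
whose entries are at most $(2/N)^{1/2}$ in absolute value. Doing this for every
group produces a real orthonormal basis of $\calH_k$. Each of its elements has the
form $F=F_Q+F_W$, with $F_Q\in Q$ and $F_W\in W$. By \eqref{classbound},
\[
\|F_Q\|_{L^\infty}\leq(2/N)^{1/2}\,Ck^{n/2}\leq C .
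\]

It remains to bound $F_W$. It is a combination of the $f_i$ with nonrandom
coefficients, so it is uniformly distributed on a sphere in $W$. The square of the
radius is at most
\[
\frac2N\,CDk^{-n}\leq\frac{CD}{m_k}.
\]
Recall that a coordinate of a uniformly distributed unit vector in $\bbR^D$ exceeds
$s$ in absolute value with probability at most $2e^{-Ds^2/2}$ (see \cite[Lemma 2.2]{Ba}).
By \eqref{Wbound}, evaluation at $x$ is a linear functional on $W$ whose squared norm
is at most $CR^{-1/2}m_k$. Therefore
\[
\operatorname{Prob}\bigl\{|F_W(x)|>\tfrac12\bigr\}\leq2e^{-c\sqrt R}=O(k^{-\infty}).
\]
Take a $\frac1{2k}$-dense subset of $S^d$ with $O(k^d)$ points. With probability
$1-O(k^{-\infty})$, all the functions $F_W$ are bounded by $\frac12$ on this set. On
each great circle $F_W$ is a trigonometric polynomial of degree at most $k$, so
Bernstein's inequality then gives $\|F_W\|_{L^\infty}\leq1$. Any such choice of the
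basis of $W$ proves the theorem.
\end{proof}

\subsection{The case of space forms}

\begin{theorem}\label{spaceforms}
Let $d\geq3$ be odd, and let $\Gamma$ be a finite group of isometries acting freely
on $S^d$. Then $S^d/\Gamma$ has a real bounded eigenbasis.
\end{theorem}

\begin{proof}
We need bounded orthonormal bases of the spaces $\calH_k^\Gamma$ of invariant
harmonics. If $-I\in\Gamma$ these vanish for odd $k$, and we take $k$ even. The group
$\overline\Gamma=\Gamma/(\Gamma\cap\{\pm I\})$ then acts on $\calH_k$ and on $G$. Let
$\kappa$ be its order, and let $\Gamma^*=\overline\Gamma\times\{\pm1\}$, where the second
factor acts on $G$ by reversing orientation. Constants may now depend on $\Gamma$.

Let $g\in\Gamma\setminus\{\pm I\}$. It has no eigenvalue $1$. It has no eigenvalue
$-1$ either, since otherwise $g^2=I$ and hence $g=-I$. So $gx$ stays away from
$\pm x$, uniformly in $x$. If $\gamma=x\wedge\eta$ and $|g\gamma\mp\gamma|\leq s$, then
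$\gamma$ passes within $Cs$ of $gx$, and this confines $\eta$ to two caps of radius
$Cs$. Thus
\begin{equation}\label{fixed}
\nu_x\{\gamma:|g\gamma\mp\gamma|\leq s\}\leq Cs^{2n}.
\end{equation}

In \S\ref{boxes}, define the walls using all the functions $u_l\circ g$, $g\in\Gamma$.
These also come from invertible matrices, so \eqref{walls} holds for them. Each old
piece is cut into boundedly many new ones, and $\Gamma^*$ permutes the new pieces.
Discard the pieces with nontrivial stabilizer. By \eqref{fixed} their union has
$\nu_x$-measure at most $C\rho^{2n}\leq CR^{-1/2}$. Select one piece from each
remaining orbit, and define boxes and packets as before. The $\Gamma^*$-translates of
the boxes are at least $c\sqrt R\,\delta$ apart, and Lemma \ref{thin} holds for the
complement $E$ of all translates of the cores.

Now define $Q$ using the invariant functions
\[
\kappa^{-1/2}\sum_{g\in\overline\Gamma}g\,p_J
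\]
in place of the $p_J$. By the separation of the translates, their inner products,
with each other and with their conjugates, agree with those of the $p_J$ up to
$O(k^{-\infty})$. The proof of Proposition \ref{classes} goes through when
properties (c) and (d) are used at each of the points $gx$.

Let $W$ be the orthogonal complement of $Q$ in the real part of $\calH_k^\Gamma$. A
function $f\in W$ is invariant, so it is orthogonal to each $p_J$, and
$|\ip{f}{b_\gamma}|$ is $\Gamma^*$-invariant. Hence \eqref{Wbound} and the bound
$\dim W\leq CR^{-1/2}m_k$ are proved as before.

Finally, let $P_\Gamma$ be the projector onto $\calH_k^\Gamma$. If
$|g\gamma-\gamma|>\rho$ for all $g\in\Gamma\setminus\{\pm I\}$, then
$\|P_\Gamma b_\gamma\|^2=\kappa^{-1}+O(k^{-\infty})$ by \eqref{overlap}. By \eqref{fixed}
this holds outside a set of measure $O(\rho^{2n})=o(\delta)$. Formula \eqref{trace},
applied to $P_\Gamma$, gives $\dim\calH_k^\Gamma\geq cm_k$, and so $\dim Q\geq cm_k$.
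Applied to $P_W$ on the set $\{|u_1|\leq\delta\}$, it gives $\dim W\geq ck^n$. Thus
Propositions \ref{classes} and \ref{residual} remain true, and they are all that the
proof of Theorem \ref{main} requires.
\end{proof}

\subsection{Non-flat examples}

The products of the elements of bounded eigenbases of two manifolds form a bounded
eigenbasis of their Riemannian product. We can apply this to $S^3$ and a flat torus,
or to two odd dimensional spheres. Together with Theorem \ref{main}, this gives:

\begin{theorem}
In every dimension $N\geq3$ there is a closed Riemannian manifold that is not flat
and has a bounded eigenbasis. If $N\neq4$, it can be taken to be simply connected.
\end{theorem}

\begin{remark}
Lemma \ref{noncrossing} has no analogue for even $d$. In a parallel frame along a
great circle, the determinant of $d-1$ normal Jacobi fields is multiplied by
$(-1)^{d-1}$ after half a period, so it must vanish somewhere. The present method
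therefore says nothing about $S^2$.
\end{remark}

\section{Perturbations by potentials}

Let $V$ be a smooth real function on $S^d$, and let $\Pi_k$ be the projector onto
$\calH_k$. For large $k$, the operator $\Delta+V$ has a cluster of $m_k$ eigenvalues
$\lambda_k+\mu_{k,j}$, with $|\mu_{k,j}|\leq\|V\|_{L^\infty}$. By \cite{Wei}, the shifts
$\mu_{k,j}$ agree up to $O(1/k)$ with the eigenvalues of $\Pi_kV\Pi_k$, and
$\Pi_kV\Pi_k$ is the restriction to $\calH_k$ of a self-adjoint pseudodifferential
operator of order zero with principal symbol $V^{\av}$. G\aa rding's inequality, and a
test on Gaussian beams, then show that
\begin{equation}\label{top}
\max\operatorname{Spec}\bigl(\Pi_kV\Pi_k|_{\calH_k}\bigr)\longrightarrow\max_GV^{\av}.
\end{equation}

The following observation is close to the results of \cite{MR} on the quantum limits
of $\Delta+V$. It shows that Theorem \ref{main} depends on the exact degeneracy of
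the clusters.

\begin{theorem}
Suppose that the great circles at which $V^{\av}$ attains its maximum cover a set
$K\subset S^d$ of measure zero. Then $\Delta+V$ has no uniformly bounded orthonormal
basis of eigenfunctions.
\end{theorem}

\begin{proof}
Any such basis contains, for each large $k$, an eigenfunction $\psi_k$ belonging to
the top eigenvalue of the $k$-th cluster. The vector $(\Delta-\lambda_k)\psi_k$ is
bounded in $L^2$ and orthogonal to $\calH_k$. Hence
$\|\psi_k-\Pi_k\psi_k\|=O(1/k)$ and $\ip{(\Delta-\lambda_k)\psi_k}{\psi_k}=O(1/k)$. By
\eqref{top}, it follows that $\ip{V\psi_k}{\psi_k}\to\max V^{\av}$.

Let $h\geq0$ be smooth and vanish near the compact set $K$. Then $h^{\av}$ vanishes
near the set where $V^{\av}$ is maximal, so $\max(V+sh)^{\av}=\max V^{\av}$ for some
$s>0$. Applying \eqref{top} to $V+sh$, we get
\[
\ip{(V+sh)\psi_k}{\psi_k}\leq\max V^{\av}+o(1).
\]
Thus $\int h|\psi_k|^2\to0$. We can take $h=1$ outside a set of arbitrarily small
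measure, and so $\|\psi_k\|_{L^\infty}\to\infty$.
\end{proof}

The hypothesis holds, for example, for every nonzero multiple of
$V=\sum a_ix_i^2$ with distinct coefficients $a_i$. In that case $K$ is a single
great circle.

\appendix
\section{Proof of Lemma \ref{wilson}}

By the theorem of Coifman and Meyer \cite{CM}, there is a real function
$g\in C_0^\infty(\bbR)$ such that the functions
\[
\phi_{p,q}(s)=\sqrt2\,g(s-p)\cos\bigl(\pi(q+\tfrac12)(s-p)\bigr),\qquad
p\in\bbZ,\quad q=0,1,2,\dots,
\]
form an orthonormal basis of $L^2(\bbR)$. For $X=(s_0+i\sigma)/\sqrt2$, the operator
$T_X$ is, up to a phase, translation by $s_0$ followed by multiplication by
$e^{i\sigma s}$. Put
\[
a_{p,q}=\bigl(p+i\pi(q+\tfrac12)\bigr)/\sqrt2 .
\]
Writing the cosine as a sum of two exponentials, we see that $\sqrt2\,\phi_{p,q}$ is
the sum of $T_{a_{p,q}}g$ and $T_{\overline{a_{p,q}}}\,g$, each multiplied by a phase.
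Now $|\ip{T_ag}{e_X}|=|\ip{g}{e_{X-a}}|$, and
\[
|\ip{g}{e_X}|=\pi^{-1/4}\Bigl|\int g(s)\,e^{-(s-s_0)^2/2}\,e^{-i\sigma s}\,ds\Bigr| .
\]
The right-hand side decays rapidly in $s_0$ because $g$ has compact support, and
integration by parts shows that it decays rapidly in $(s_0,\sigma)$ jointly. The
points $a_{p,q}$ lie in a translate of a lattice, so the lemma follows. \qed

\end{document}
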